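\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[bf,small]{titlesec}
\titleformat{\section}{\bf\large}{\thesection.\,}{0.24em}{}
\titleformat{\subsection}[runin]{\bf}{\thesubsection.\,}{0.5em}{}
\titleformat{\subsubsection}[runin]{\rm}{(\thesubsubsection)}{0.5em}{}
\makeatletter\let\c@equation\c@subsubsection\makeatother
\renewcommand{\theequation}{\thesubsubsection}

\newcommand{\ES}{\mathscr{S}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\hO}{\widehat{O}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dlog}{dlog}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
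\newtheorem{introth}{Theorem}
\renewcommand{\theintroth}{\Alph{introth}}

\begin{document}

\title[Semistable reduction at positive depth]{Semistable reduction of certain unitary Shimura varieties at a level of positive depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Shimura varieties of Harris and Taylor attached to $\GL_n$ over a $p$-adic field, $p>2$, at the level where simple supercuspidal representations appear. We prove that they have potentially semistable reduction, for all $n$ if the residue field is $\mathbb{F}_p$, and for all residue fields if $p\nmid n$. A log smooth model is obtained by three explicit blow-ups and a wildly ramified base change. For $p\nmid n$ this model is independent of all choices and carries the prime-to-$p$ Hecke action.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Sh_K$ be a Shimura variety, and let $v$ be a place of its reflex field above a prime $p>2$. One would like to have an integral model of $\Sh_K$ at $v$ whose singularities are mild and which does not depend on the way it was built. What is known about this depends very much on the level at $p$.

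\subsection{} For parahoric level and data of abelian type, models were constructed by Kisin and Pappas \cite{KP}. Zhang \cite{Zh} proved that they do not depend on the auxiliary choices, and that they are functorial in several cases. Pappas and Rapoport \cite{PR1} then characterized such models by means of shtukas. Existence, uniqueness and functoriality are now known for all data of abelian type, see \cite{DHKZ}, \cite{DY} and \cite{MW}. The singularities can be studied on the local model, and in many cases this leads to semistable modifications, see e.g.\ \cite{YZZ}.

\subsection{} Much less is known at deeper level. The best understood examples are the modular curves and the unitary Shimura varieties of Harris and Taylor \cite{HT}. Drinfeld level structures give regular models for them at all principal levels, but the special fibers have components of multiplicity divisible by $p$. As for semistable reduction, the situation is as follows.

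\subsubsection{} In dimension one, Weinstein \cite{We} constructed semistable models at all levels.

\subsubsection{} In higher dimension, the known models have level of depth zero. The Iwahori model is semistable by Taylor and Yoshida \cite{TY}. The pro-$p$ Iwahori level gives a tame covering of it, see \cite{HR}, and \cite{PR2} for other groups. Yoshida \cite{Yo} resolved the Lubin--Tate space of first principal level.

\subsubsection{} In positive depth, Boyarchenko and Weinstein \cite{BW} and Imai and Tsushima \cite{IT1}, \cite{IT2} found affinoids in the Lubin--Tate space of infinite level whose reductions realize certain supercuspidal representations. Those of Imai and Tsushima realize the simple supercuspidal representations of \cite{GR}. These affinoids are small, and they do not cover the space.

\subsection{} In this paper we treat the first level of positive depth, in every dimension. Let $\Sh_K$ be a Shimura variety of Harris and Taylor of dimension $n-1\geq 1$, as recalled in \S\ref{setting}. Let $F$ be the completion of the reflex field at $v$, with residue field $\mathbb{F}_q$. The factor of the group at $v$ is $\GL_n(F)$. Let $I\subseteq \GL_n(F)$ be an Iwahori subgroup, let $\mathfrak{P}$ be the radical of the corresponding hereditary order, and take for the level at $v$ the group
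$$I^{++}:=1+\mathfrak{P}^2.$$
Let $N$ be the largest power of $p$ dividing $n$. We assume that
\begin{equation}\label{cond}
N=q^m\ \text{ for some integer } m\geq 0.
\end{equation}
This holds for every $F$ if $p\nmid n$, and for every $n$ if $q=p$, for instance if $F=\mathbb{Q}_p$. Our main result is proved as Theorem \ref{thm-ss}.

\begin{introth}
There is a finite extension $L/F$ such that $\Sh_K\otimes_FL$ has a projective semistable model over $O_L$.
\end{introth}

Completing along the fiber above a supersingular point, one gets a semistable formal model of the Lubin--Tate space of level $I^{++}$. Theorem A is deduced from the following more precise statement, which is Theorem \ref{thm-logsm} together with Proposition \ref{prop-indep}.

\begin{introth}
Let $O'$ be the ring of integers of a large enough finite extension of $F^{\mathrm{nr}}$. Starting from the normalization of the Iwahori model in $\Sh_K$, three explicit normalized blow-ups produce a projective model $\ES_K$ over $O'$ with the following properties.
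\begin{enumerate}
\item It is log smooth, for the log structure given by the special fiber and a suitable horizontal divisor.
\item Above each supersingular point, its special fiber has an open subscheme isomorphic to the smooth affine variety
\begin{align*}
y^q-y&=\xi_1^2+\dots+\xi_{n-1}^2 &&\text{if } p\nmid n,\\
y^q-y&=\xi_1^2+\dots+\xi_{n-2}^2+\eta^{N+1} &&\text{if } p\mid n.
\end{align*}
\item If $p\nmid n$, it is independent of all choices. As the level away from $p$ varies, the $\ES_K$ then form a tower with finite \'etale transition morphisms, on which $I$ and the prime-to-$p$ Hecke operators act.
\end{enumerate}
\end{introth}

The varieties in (2) are of the kind found in \cite{IT1} and \cite{IT2}. The new point is that they are part of a model of the whole Shimura variety which is log smooth everywhere. The case $p\mid n$ is the one in which the Langlands parameters of simple supercuspidal representations are not induced from characters of tame extensions.

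The proof rests on the fact that the obstruction to log smoothness can be pushed into finitely many points. The first blow-up gives a model which is log smooth except at one point above each supersingular point (\S\ref{sec-logreg}). There the equation is, up to small terms and a tame covering,
$$(t_1\cdots t_n)^q=\pm\pi\,(1-t_1^{q-1}-\dots-t_n^{q-1}).$$
After extracting a $q$-th root of $\pm\pi$, this becomes a hypersurface in a toric scheme which is nondegenerate in the sense of Khovanskii \cite{Kh}, again with finitely many exceptions. At the exceptional points one finds new coordinates in which it is nondegenerate (\S\ref{sec-wild}). Since the bad locus is finite at each stage, Bertini's theorem turns the formal coordinates into global divisors.

The limits of these results should be stated. We do not obtain semistable models at deeper levels, for $p=2$, or when (\ref{cond}) fails. For $p\mid n$ we do not prove that the last blow-up is independent of choices.

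\section{Integral models of the Shimura varieties of Harris and Taylor}

\subsection{}\label{setting} We use the global setting of \cite{HT} and \cite{TY}. Thus $G$ is the unitary similitude group of a division algebra of degree $n$ over a CM field, with signature $(1,n-1)$ at one infinite place and $(0,n)$ at the others. The CM field contains an imaginary quadratic field in which $p$ splits, and the algebra is split at $v$. The level is $K=I^{++}K^v$, where $K^v$ is sufficiently small and of the form allowed in \cite[\S3]{TY}. We put $K_0=IK^v$. We write $\Sh_K$ and $\Sh_{K_0}$ for the corresponding moduli spaces of abelian varieties over $F$. They are finite unions of copies of the canonical models.

Let $\pi$ be a uniformizer of $F$, and $\pi'=(-1)^n\pi$. Let $O$ be the ring of integers of $F^{\mathrm{nr}}$, with completion $\hO$ and residue field $k$. Let $\ES_0$ be the base change to $O$ of the model of $\Sh_{K_0}$ defined in \cite[\S3]{TY}. It carries a chain of isogenies
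$$\alpha_i:\G_i\longrightarrow \G_{i+1},\qquad i\in\mathbb{Z}/n,$$
of one-dimensional Barsotti--Tate $O_F$-modules of height $n$, where $O_F$ acts on the Lie algebras through the structure morphism. Each $\alpha_i$ has degree $q$, and the composite of $n$ consecutive ones is $\pi$. The \emph{type} of a closed point $x$ is the nonempty set $S(x)$ of those $i$ for which $\ker\alpha_i$ is connected at $x$. We call $x$ \emph{supersingular} if $S(x)=\mathbb{Z}/n$.

\begin{theorem}\label{known}
\begin{enumerate}
\item $\ES_0$ is projective and flat over $O$, and regular of dimension $n$. The vanishing loci of the $\mathrm{Lie}\,\alpha_i$ are smooth divisors with normal crossings, and their sum is the special fiber.
\item The completed local ring of $\ES_0$ at a closed point is the universal deformation ring of the chain $(\G_i,\alpha_i)$.
\item Supersingular points exist.
\end{enumerate}
\end{theorem}
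\begin{proof}
For (1) see \cite[Proposition 3.4]{TY}. Statement (2) is the Serre--Tate theorem, as used there and in \cite[Lemma III.4.1]{HT}. For (3) see \cite[Corollary V.4.5]{HT}.
\end{proof}

\begin{lemma}\label{homog}
The completed local ring of $\ES_0$ at $x$, as an $\hO$-algebra with a chain of isogenies, depends up to isomorphism only on $S(x)$.
\end{lemma}
\begin{proof}
Over $k$ the chain is the product of a connected chain and an \'etale chain. The first is determined by $S(x)$, since there is only one formal $O_F$-module of each height, and it has only one subgroup scheme of order $q$. The second is a full flag in $(O_F/\pi)^{n-|S(x)|}$, and all such flags are conjugate under $\GL_{n-|S(x)|}(O_F)$. Now apply Theorem \ref{known} (2).
\end{proof}

\subsection{} If $(\Lambda_i)$ is the lattice chain fixed by $I$, then $I^{++}$ is the subgroup acting trivially on every $\Lambda_{i+1}/\Lambda_{i-1}$. So $\Sh_K\rightarrow\Sh_{K_0}$ classifies tuples of points $W_i\in\G_{i-1}$, $i\in\mathbb{Z}/n$, such that
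$$Z_i:=\alpha_{i-1}(W_i)$$
is a nonzero point of $\ker\alpha_i$. Let $\ES_1$ be the normalization of $\ES_0$ in $\Sh_K\otimes F^{\mathrm{nr}}$. The $W_i$ and $Z_i$ are sections of finite group schemes, so they extend to $\ES_1$.

\begin{proposition}\label{eqns}
There is a single point of $\ES_1$ above a supersingular point. Its completed local ring $R$ is regular. In suitable coordinates on the formal groups $\G_i$, the coordinates $w_i$ of the $W_i$ generate the maximal ideal of $R$. If $z_i$ is the coordinate of $Z_i$, $y_i=w_i/z_{i-1}$ and $\fb=(z_1^{q-1},\dots,z_n^{q-1})\subseteq R$, then
\begin{equation}\label{eq-z}
z_i\in(1+\fb)\,z_{i-1}^q\,(y_i^q-y_i),
\end{equation}
\begin{equation}\label{eq-pi}
\pi'\prod_i(y_i^q-y_i)\in 1+\fb.
\end{equation}
\end{proposition}
\begin{proof}
Let $(R_0,\m_0)$ be the completed local ring of $\ES_0$ at the supersingular point. Over $k$ there are coordinates in which $\alpha_i(T)=T^q$ for all $i$, and $[\zeta](T)=\zeta T$ for $\zeta\in\mu_{q-1}$. By averaging over $\mu_{q-1}$, we lift them to $R_0$ so that the last identity still holds. Then $\alpha_i(\zeta T)=\zeta\alpha_i(T)$, and Weierstrass preparation gives
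$$\alpha_i(T)=E_i(T)\,(T^q-b_iT),\qquad E_i\equiv1 \bmod \m_0 .$$
By Theorem \ref{known} (1), the $b_i$ generate $\m_0$. Since $\prod_i\alpha_i'(0)=\pi$, we have $\pi'\in(1+\m_0)\prod_ib_i$. The ring
$$R=R_0[[z_i,w_i]]\big/\big(z_i^{q-1}-b_i,\ \alpha_{i-1}(w_i)-z_i\big)$$
is local, and finite free over $R_0$. Its generic fiber is the pullback of $\Sh_K$. As $z_i\in(w_i)$, its maximal ideal is generated by the $n$ elements $w_i$. So $R$ is regular, and hence it is the completion of $\ES_1$. We have $\fb=\m_0R$, and (\ref{eq-z}) is the relation $z_i=\alpha_{i-1}(w_i)$. Taking the product of (\ref{eq-z}) over all $i$ gives (\ref{eq-pi}).
\end{proof}

\subsection{} We end this section with conventions and standard facts from logarithmic geometry, for which we refer to \cite{Ka} and \cite{Ni}. Monoids are written multiplicatively. Let $O'$ be the ring of integers of a finite extension of $F^{\mathrm{nr}}$, with uniformizer $\varpi$. A \emph{pair} $(\mathcal{Y},D)$ consists of a normal flat $O'$-scheme of finite type and a divisor containing the special fiber. If $D$ is not mentioned, it is the special fiber. Let $(C,\m)$ be the completed local ring at a closed point of the special fiber. A \emph{monomial} is an element of $C$ which is invertible outside $D$. We write $\n$ for the ideal generated by the monomials lying in $\m$.

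\subsubsection{}\label{L1} The pair is \emph{log regular} at the point if
$$C\cong \hO'[[P]][[x_1,\dots,x_d]]/(\varpi-\varepsilon\theta)$$
with $D$ corresponding to the toric boundary. Here $P$ is a sharp, fine and saturated monoid, $1\neq\theta\in P$, and $\varepsilon$ is a unit. Every ring of this form is normal and Cohen--Macaulay, of dimension $d+\mathrm{rk}\,P$. Its monomials are the elements of $C^\times P$, and $C/\n=k[[x_1,\dots,x_d]]$.

\subsubsection{}\label{L2} The logarithmic cotangent space is then
$\widetilde\Omega=(P^{\mathrm{gp}}\otimes k)\oplus\m/(\n+\m^2)$. It contains $\dlog m$ for each monomial $m$, and $dg$ for each $g\in C$. We have $dg=0$ for $g\in\n$. The fiber of the sheaf of logarithmic differentials over $O'$ is $\Omega=\widetilde\Omega/\langle\dlog\varpi\rangle$. The pair is \emph{log smooth} at the point if and only if it is log regular and $\dlog\varpi\neq0$ in $\widetilde\Omega$.

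By Artin approximation \cite{Ar}, these formal conditions agree with the usual \'etale local ones, and they are open. If $\mathcal{Y}$ is projective, it suffices to check them at closed points.

\subsubsection{}\label{L3} Log smoothness is preserved by normalized blow-ups of ideals generated by monomials, and by normalized base change in $O'$. For a log smooth pair the latter is the base change of fine and saturated log schemes. In both cases $\Omega$ is unchanged. The special fiber becomes reduced after a base change whose ramification index is divisible enough.

\subsubsection{}\label{L4} Suppose that the pair is log smooth at the point, that $g\in\m$, and that $dg\neq0$ in $\Omega$. Then the hypersurface $\{g=0\}$, with the boundary induced by $D$, is log smooth at the point. So is the pair $(\mathcal{Y},D\cup\{g=0\})$.

\section{Toric modifications of hypersurfaces}

\subsection{}\label{setup-key} Let $(C,\m)$ be a completed local ring of a log smooth pair, with $\n=\m$ and $\dim C\geq3$. Let $\fa$ be an $\m$-primary ideal generated by monomials, and $\widetilde C\rightarrow\Spec C$ its normalized blow-up. Let $m_1,\dots,m_s$ be monomials which are integral over $\fa$, and let
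$$f\equiv c_1m_1+\dots+c_sm_s \pmod{\m\fa},\qquad c_j\in C.$$
At a closed point of $\widetilde C$, the ideal $\fa$ is generated by one monomial $m$. We write $\lambda(m_j)\in k$ for the value of $m_j/m$ there, and $\bar c_j\in k$ for the residue of $c_j$. The point is called \emph{degenerate} if
$$\sum_j\bar c_j\lambda(m_j)=0\quad\text{and}\quad\sum_j\bar c_j\lambda(m_j)\dlog m_j=0\ \text{ in }\Omega.$$
The local equations $f/m=0$ define a subscheme $\mathcal{V}\subseteq\widetilde C$.

\begin{lemma}\label{key}
Assume that $C/(f)$ is normal and that there are only finitely many degenerate points. Then $\mathcal{V}$ is the normalized blow-up of $\Spec C/(f)$ along $\fa$, and it is log smooth at each of its nondegenerate closed points.
\end{lemma}
\begin{proof}
By (\ref{L3}), $\widetilde C$ is log smooth, with the same $\Omega$ at every closed point. The ideal $\m$ is generated by monomials, and they vanish at such a point. So multiples of elements of $\m$ have zero differential there, and
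$$d(f/m)=\sum_j\bar c_j\lambda(m_j)\,(\dlog m_j-\dlog m).$$
The point lies on $\mathcal{V}$ exactly when $\sum\bar c_j\lambda(m_j)=0$, and then the terms in $\dlog m$ cancel. The second assertion now follows from (\ref{L4}).

The scheme $\mathcal{V}$ is a Cartier divisor in a Cohen--Macaulay scheme, and has dimension at least $2$. It is flat over $O'$ at nondegenerate points, so none of its components lies in the closed fiber. It is normal outside the degenerate points, hence normal by Serre's criterion. Finally, it is finite and birational over the blow-up of $\Spec C/(f)$.
\end{proof}

\begin{lemma}\label{bertini}
Let $(\mathcal{Y},D)$ be a projective pair with reduced special fiber, which is log smooth at all closed points outside a finite set $\Sigma$. For each $y\in\Sigma$, let an element $g_y$ and an open ideal $\fb_y$ of $\widehat{\mathcal{O}}_{\mathcal{Y},y}$ be given. Then there is an effective Cartier divisor $H$, having at each $y\in\Sigma$ an equation congruent to $g_y$ modulo $\fb_y$, such that $(\mathcal{Y},D\cup H)$ is log smooth at all closed points outside $\Sigma$.
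\end{lemma}
\begin{proof}
Outside $\Sigma$, the special fiber is a finite union of smooth strata, with completed local rings $C/\n$. Since the special fiber is reduced, the element $\theta$ of (\ref{L1}) is not a $p$-th power in $P^{\mathrm{gp}}$. So the cotangent space of each stratum injects into $\Omega$. By (\ref{L4}), it suffices that $H$ meet the strata transversally.

Let $\mathcal{I}$ be the ideal sheaf defined by the $\fb_y$. Take a sufficiently ample line bundle $\mathcal{L}$. It has a section $s_0$ with the prescribed jets at $\Sigma$, and $H^0(\mathcal{Y},\mathcal{I}\mathcal{L})$ surjects onto the first-order jets at every closed point outside $\Sigma$. At a given point of a stratum of dimension $d$, the sections $s\in H^0(\mathcal{Y},\mathcal{I}\mathcal{L})\otimes k$ for which $s_0+s$ is not transversal form an affine subspace of codimension $d+1$. So a general $s$ works at all points.
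\end{proof}

\section{A log regular model}\label{sec-logreg}

\subsection{} Let $J_i$ be the ideal of the closed subscheme $\{W_i=0,\ Z_{i-1}=0\}$ of $\ES_1$. It is the unit ideal on the generic fiber. We define
$$\ES_2:=\text{the normalized blow-up of }\ES_1\text{ along }J_1\cdots J_n.$$
On $\ES_2$, the ideal of $\{Z_{i-1}=0\}$ is the product of the invertible ideal $J_i$ and an ideal $\mathfrak{t}_i$.

Let $P$ be the following monoid. In the free abelian group on $s_1,\dots,s_n$, put $t_i=s_{i-1}^q/s_i$, and let $P$ be the saturation of the submonoid generated by the $t_i$. The $t_i$ generate a subgroup of index $q^n-1$, and
\begin{equation}\label{eq-s}
s_i^{q^n-1}=t_{i+1}^{q^{n-1}}\,t_{i+2}^{q^{n-2}}\cdots t_{i+n},
\end{equation}
so that $s_i\in P$. We set $\tau=t_1\cdots t_n$ and $u_i=t_i^{q-1}$.

\begin{proposition}\label{logreg}
The ideals $\mathfrak{t}_i$ have exactly one common zero $b_x$ above each supersingular point $x$, and no other. The scheme $\ES_2$ is log regular, and it is log smooth over $O$ at all closed points except the $b_x$. Moreover
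$$\widehat{\mathcal{O}}_{\ES_2,b_x}\cong\hO[[P]]/(\tau^q-\pi'e),$$
where $t_i$ corresponds to $z_{i-1}/w_i$, and $e\in\hO[[P]]$ satisfies
\begin{equation}\label{eq-e}
e\equiv1-u_1-\dots-u_n \pmod{(u_iu_j,\ u_is_i^{q-1})_{i,j}}.
\end{equation}
\end{proposition}
\begin{proof}
If $\ker\alpha_{i-1}$ is \'etale at a point, then $Z_{i-1}$ does not vanish above it. So the common zeros of the $\mathfrak{t}_i$ lie above supersingular points. Fix such a point $x$, and use the notation of Proposition \ref{eqns}. We proceed in four steps.

\textbf{Claim 1:} $\ES_2$ is log regular above $x$. The blow-up of $J_1\cdots J_n$ is the closure of the graph of $(y_1,\dots,y_n)$ in $(\mathbb{P}^1_R)^n$. Let $B$ be its completed local ring at a closed point $(\bar y_1,\dots,\bar y_n)\in\mathbb{P}^1(k)^n$. We define $s_i,t_i\in B$ by the table below. Its last column follows from (\ref{eq-z}), and $[\bar y_i]$ is the Teichm\"uller lift.
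$$\begin{array}{l|c|c|c|c}
 & s_i & t_i & z_{i-1} & z_i\text{ up to a unit}\\ \hline
\bar y_i=\infty & w_i & 1/y_i & s_it_i & s_i^q\\
\bar y_i\in\mathbb{F}_q & z_{i-1} & y_i-[\bar y_i] & s_i & s_i^qt_i\\
\bar y_i\in k\smallsetminus\mathbb{F}_q & z_{i-1} & y_i-[\bar y_i] & s_i & s_i^q
\end{array}$$
The $s_i$ and $t_i$ generate the maximal ideal of $B$. Let $\Lambda$ be the set of $i$ belonging to the first two rows. Comparing the two expressions for each $z_i$, we get $n$ relations
$$s_{i+1}\,t_{i+1}^{\delta_{i+1}}=(\text{unit})\cdot s_i^q\,t_i^{\delta'_i},$$
where $\delta_i,\delta_i'\in\{0,1\}$ are both zero for $i\notin\Lambda$. Units of $B$ have $(q^n-1)$-th roots. So we may multiply the $s_i$ by units in such a way that all the units in these relations become $1$.

Let $M$ be the abelian group with generators $s_i$ (all $i$) and $t_i$ ($i\in\Lambda$), subject to these relations. The $t_i$ generate a free subgroup of rank $|\Lambda|$ and index $q^n-1$. In particular the torsion of $M$ has order prime to $p$. Let $Q\subseteq M$ be the submonoid spanned by the generators, and $\theta\in Q$ the class of $\prod_iz_i^{q-1}$. As $\pi$ is a unit times $\theta$ in $B$, there is a surjection
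$$B':=\hO[[Q]][[t_i:i\notin\Lambda]]/(\pi-\varepsilon\theta)\longrightarrow B$$
for some unit $\varepsilon$. Replace $Q$ by its saturation in $M$, which is the product of the torsion of $M$ and a sharp monoid. We get a finite $B'$-algebra $B''$ which is a product of $n$-dimensional rings of the form (\ref{L1}). Every generator of $Q$ divides $\theta$, so $B'[1/\pi]=B''[1/\pi]$. The ring $B$ is reduced, flat over $\hO$ and of pure dimension $n$. Hence its normalization is a product of some of the factors of $B''$, which proves the claim. We also see that $\widetilde\Omega$ has the basis $\dlog t_i$ ($i\in\Lambda$), $dt_i$ ($i\notin\Lambda$).

The ideal $\mathfrak{t}_i$ is generated by $z_{i-1}/s_i$, so it vanishes exactly when $\bar y_i=\infty$. If this holds for all $i$, then $M$ is free on the $s_i$ and the saturation of $Q$ is $P$. So $B''$ is local, and we get a single point $b_x$. There $y_i^q-y_i=t_i^{-q}(1-u_i)$, and $\fb$ is generated by the $u_is_i^{q-1}$. Thus (\ref{eq-pi}) reads $\tau^q=\pi'e$ with $e$ as in (\ref{eq-e}). This gives the stated completed local ring.

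\textbf{Claim 2:} $\ES_2$ is log smooth at every closed point above $x$ other than $b_x$. As $\fb\subseteq\n$, the relation (\ref{eq-pi}) gives
$$\dlog\pi=-\sum_i\dlog(y_i^q-y_i)\quad\text{in }\widetilde\Omega.$$
In the three rows of the table, $\dlog(y_i^q-y_i)$ is respectively $0$, $\dlog t_i$, and a nonzero multiple of $dt_i$. So $\dlog\pi\neq0$ unless all $\bar y_i$ are $\infty$.

\textbf{Claim 3:} $b_x$ is isolated in the locus where $\ES_2$ is not log smooth. The scheme
\begin{equation}\label{eq-A}
\A=\Spec O[P][E^{\pm1}]/(\tau^q-\pi'E)
\end{equation}
is log smooth over $O$. Its logarithmic differentials are free on the $\dlog t_i$, and $dE=qE\sum\dlog t_i$. Let $a\in\A$ be the closed point where $E=1$ and all $t_i$ vanish. The completion of $\ES_2$ at $b_x$ is the hypersurface $E=e$ in the completion of $\A$ at $a$, with the induced log structure. Put $\mathfrak{u}=(u_1,\dots,u_n)$. Then
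\begin{equation}\label{eq-p}
p\in(\pi)=(\tau^q)\subseteq\m\mathfrak{u}.
\end{equation}
Logarithmic derivations preserve the monomial ideal in (\ref{eq-e}), and this ideal lies in $\m\mathfrak{u}$. So the coefficient of $\dlog t_i$ in $d(E-e)$ is $-u_i$ modulo $\m\mathfrak{u}$. By Nakayama's lemma these coefficients generate $\mathfrak{u}$, which is an open ideal of $\widehat{\mathcal{O}}_{\ES_2,b_x}$. Hence $\dim\Omega=n-1$ at all other closed points near $b_x$, and the claim follows from (\ref{L2}).

\textbf{Claim 4:} $\ES_2$ is log smooth above every closed point which is not supersingular. We use the homogeneity argument of \cite[\S5.2]{KM}. Remove the $b_x$ from the locus where $\ES_2$ is not log smooth. By Claims 2 and 3, what remains is closed, and its image $\mathcal{Z}\subseteq\ES_0$ is a closed set containing no supersingular point. By Theorem \ref{known} (1) and (3), the complement of $\mathcal{Z}$ contains closed points of every type. The construction of $\ES_2$ commutes with completion of $\ES_0$. So by Lemma \ref{homog}, whether a closed point lies in $\mathcal{Z}$ depends only on its type. Hence $\mathcal{Z}$ is empty.
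\end{proof}

\section{A log smooth model after wild base change}\label{sec-wild}

\subsection{} From now on $O'$ is large enough. We require that it contain an element $r$ with $r^{nq^2}=\pi'$, together with a $2N(N+1)(q-1)$-th root of $r$, and that the normalization $\ES_2'$ of $\ES_2\otimes O'$ have reduced special fiber. Finitely many further enlargements will be made below. We put
$$\rho=r^{nq},\qquad u_0=r^{q(q-1)},\qquad\text{so that}\quad \rho^q=\pi',\quad u_0^n=\rho^{q-1}.$$
In this section the index $i$ runs from $1$ to $n$, so $u_0$ is not one of the $u_i$. We define
$$\ES_3:=\text{the normalized blow-up of }\ES_2'\text{ along }\mathfrak{t}_1^{q-1}+\dots+\mathfrak{t}_n^{q-1}.$$
Enlarging $O'$ replaces $\ES_3$ by its normalized base change. Let $\Sigma$ be the set of closed points of $\ES_3$ above the $b_x$ at which all the ratios $u_i/u_j$ are units with residue $1$.

\subsection{}\label{ambient} We first describe $\ES_2'$ above $b_x$. The normalization of $\A\otimes O[\rho]$ is
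$$\Spec O[\rho][P][T^{\pm1}]/(\tau-\rho T),\qquad E=T^q.$$
Indeed this scheme is log smooth over $O[\rho]$, it is finite over $\A\otimes O[\rho]$, and it has the same generic fiber. Let $(C,\m)$ be the completed local ring of the normalization of $\A\otimes O'$ at a point above $a$, and put $v=T-1\in\m$. Then $C$ has dimension $n+1$, and $C/\n$ has dimension one. The $\dlog t_i$ form a basis of $\Omega$, and $dv=\sum_i\dlog t_i$. Set
$$f=(1+v)^q-e\in C.$$

Base change of fine and saturated log schemes commutes with strict closed immersions. So the rings $C/(f)$ are the completed local rings, above $b_x$, of the fine and saturated base change of $\ES_2$ to $O'$. They are Cohen--Macaulay of dimension $n\geq2$, and by Proposition \ref{logreg} this base change is normal at all other points. It is therefore normal, and equal to $\ES_2'$.

\begin{proposition}\label{second}
The set $\Sigma$ is finite, and it has points above each $b_x$. There is a horizontal divisor $H$ on $\ES_3$, disjoint from $\Sigma$, such that $\ES_3$, with boundary the union of $H$ and the special fiber, is log smooth at all closed points outside $\Sigma$.
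\end{proposition}
\begin{proof}
Choose $c\in O^\times$ with $\bar c^{\,qn}\neq(-n)^n$ in $k$. The ideal
$$\fa=\big(u_1,\dots,u_n,(v-cr^{q-1})^q\big)\subseteq C$$
is $\m$-primary. Apply Lemma \ref{bertini} to $\ES_2'$ and the points above the $b_x$. We get a divisor whose equation at each of these points is the image of an element
$$v_*\equiv v-cr^{q-1}\pmod{\m\fa}$$
of $C$, and which can be added to the boundary at all other closed points without losing log smoothness. Let $H$ be its strict transform on $\ES_3$.

We add $\{v_*=0\}$ to the boundary of $\Spec C$. By (\ref{L4}) the result is log smooth, and now $\n=\m$. The new space $\Omega$ is generated by $\dlog v_*$ and the $\dlog t_i$, with the single relation $\sum_i\dlog t_i=0$. By Nakayama's lemma, $\fa=(u_1,\dots,u_n,v_*^q)$. By (\ref{eq-e}) and (\ref{eq-p}),
$$f\equiv v_*^q+u_1+\dots+u_n+c^qu_0\pmod{\m\fa}.$$
Since $u_1\cdots u_n=T^{q-1}u_0^n$, the monomial $u_0$ is integral over $\fa$, and $\lambda(u_0)^n=\prod_i\lambda(u_i)$. So we are in the situation of \S\ref{setup-key}.

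At a closed point of $\mathcal{V}$ the $\lambda(u_i)$ are not all zero. Otherwise $\lambda(u_0)$, and then $\lambda(v_*^q)$, would vanish too. We have $\dlog v_*^q=\dlog u_0=0$ and $\dlog u_i=-\dlog t_i$. So the point is degenerate if and only if
$$\lambda(u_1)=\dots=\lambda(u_n).$$
In that case $\lambda(u_0)/\lambda(u_1)$ is an $n$-th root of unity $\omega$, and $\lambda(v_*^q)/\lambda(u_1)=-n-\bar c^{\,q}\omega$. This is nonzero by the choice of $c$, so the point is not on $H$.

As $\fa$ is generated by a system of parameters, $(u_1:\dots:u_n:v_*^q)$ defines a finite surjection from the closed fiber of $\widetilde C$ to $\mathbb{P}^n_k$. Hence there are only finitely many degenerate points. There is at least one, because $f/m$ is a section of an ample line bundle on the preimage of the line $u_1=\dots=u_n$.

By Lemma \ref{key}, $\mathcal{V}$ is the normalized blow-up of $\Spec C/(f)$ along $\fa$. One of the $u_i$ generates $\fa$ at each closed point of $\mathcal{V}$, so it is also the normalized blow-up along $(u_1,\dots,u_n)$. Thus $\mathcal{V}$ is the pullback of $\ES_3$, its degenerate points are the points of $\Sigma$, and Lemma \ref{key} gives log smoothness at the others.
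\end{proof}

\begin{lemma}\label{normalform}
After enlarging $O'$, the completed local ring of $\ES_3$ at a point of $\Sigma$ has the following form, where $h$ and $h_1$ are units.
\begin{enumerate}
\item If $p\nmid n$, it is the quotient of $\hO'[[Y,\xi_1,\dots,\xi_{n-1}]]$ by
$$Y^q-r^{q-1}Y+hr^q+\sum_j\xi_j^2.$$
\item If $p\mid n$, it is the quotient of $\hO'[[Y,\xi_1,\dots,\xi_{n-2},\eta]]$ by
$$Y^q-r^{q-1}Y+hr^q+\sum_j\xi_j^2+h_1\eta^{N+1}+h_2\sigma^{N-1}\eta^2,$$
where $\sigma\in O'$ satisfies $\sigma^{N/q}=r$, and $h_2$ is a power series.
\end{enumerate}
Here $r$ may have to be multiplied by a root of unity depending on the point.
\end{lemma}
\begin{proof}
Keep the notation of the previous proof, and let $C'$ be the completed local ring of $\widetilde C$ at the point. Multiplying $r$ by a root of unity of order prime to $p$, without changing $\rho$, we arrange that $U_i:=u_i/u_0$ has residue $1$ for all $i$. The relation $u_0^n=\rho^{q-1}$ still holds.

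The elements $t_i/r^q$ and $v_*/r^{q-1}$ are units of the normal ring $C'$. By (\ref{eq-s}), so is $s_i/r^{q/(q-1)}$. Hence every monomial of $C'$ is a unit times a power of $\varpi$, and $C'$ is a power series ring over $\hO'$. Put $V=v/r^{q-1}$. Modulo $\varpi$ it differs from $v_*/r^{q-1}$ by a constant. So $dV,dU_2,\dots,dU_n$ form a basis of $\Omega$, and $V,U_2,\dots,U_n$ are coordinates on $C'$ up to translation.

Our ring is $C'/(f/u_0)$. We compute modulo $r^q$, noting that $C'/(r^q)$ is a $k$-algebra. The elements $p/u_0$, $u_iu_j/u_0$, $u_is_i^{q-1}/u_0$ and $v^2$ are all divisible by $r^q$. Therefore
$$f/u_0\equiv V^q+U_1+\dots+U_n,\qquad U_1\cdots U_n=(1+v)^{q-1}\equiv1-r^{q-1}V.$$
Let $\Theta$ be the element with residue $1$ such that $\Theta^{q-1}=(U_2\cdots U_n)^{-1}$. Put $Y_0=V/\Theta$, and $X_i=U_i/\Theta^q$ for $i\geq2$. These are again coordinates, and $X_2\cdots X_n=\Theta^{1-qn}$. Write $\wp(Y)=Y^q-r^{q-1}Y$, which is additive modulo $p$. Eliminating $U_1$, we get
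\begin{equation}\label{eq-AS}
\frac{f}{u_0\Theta^q}\equiv\wp(Y_0)+\Phi\pmod{r^q},\qquad \Phi=(X_2\cdots X_n)^{1/(qn-1)}+X_2+\dots+X_n.
\end{equation}

We use the following observation. On the torus $\{x_1\cdots x_l=1\}$ over $k$, the function $x_1+\dots+x_l$ has a critical point at $(1,\dots,1)$, with Hessian determinant $l$ in the coordinates $x_2,\dots,x_l$. If $p\nmid l$, then by the Morse lemma it equals $l$ plus the sum of the squares of $l-1$ formal coordinates.

Suppose that $p\nmid n$. Since $1/(qn-1)\equiv-1$ modulo $q$, and $q\geq3$, the series $\Phi$ agrees over $k$ up to second order with the function just considered, for $l=n$. So $\Phi\equiv n+\sum\xi_j^2$ in suitable coordinates. We let $Y$ be $Y_0$ plus a root of $\wp=n$.

Suppose that $p\mid n$. Put $U=(X_2\cdots X_n)^{1/(n-1)}$. Apply the observation to the $X_i/U$, with $l=n-1$, and multiply the resulting coordinates by $U^{1/2}$. This gives
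$$\Phi\equiv U^{(n-1)/(qn-1)}-U+\sum_{j=1}^{n-2}\xi_j^2\equiv U\varphi(U)^N+\sum_{j=1}^{n-2}\xi_j^2,$$
where $\varphi(U)=U^{-\kappa}-1$ and $\kappa=\frac{n(q-1)}{N(qn-1)}\in\mathbb{Z}_p^\times$. By Weierstrass preparation, after enlarging $O'$ there is $\beta\in\hO'$ with residue $1$ such that
\begin{equation}\label{eq-beta}
\varphi(\beta^N)^N+\sigma^{N-1}\beta\,\varphi'(\beta^N)=0.
\end{equation}
Write $U=\beta^N+\eta$ and $\varphi(U)=\varphi_0+\eta\psi(\eta)$. Then $\psi$ is a unit, and $\psi(0)=\varphi'(\beta^N)$. With $g=\beta\eta\psi$ we have
$$U\varphi(U)^N\equiv(\beta\varphi_0)^N+g^N+\varphi_0^N\eta+\psi^N\eta^{N+1}.$$
Here we use (\ref{cond}), say $N=q^m$. The element $Y_1=\sum_{j=0}^{m-1}r\sigma^{-q^j}g^{q^j}$ lies in $C'$, because $\sigma^{q^{m-1}}=r$. A telescoping sum gives $\wp(Y_1)\equiv g^N-\sigma^{N-1}g$. Hence
$$U\varphi(U)^N\equiv\wp(Y_1)+(\beta\varphi_0)^N+\big(\varphi_0^N+\sigma^{N-1}\beta\psi(\eta)\big)\eta+\psi^N\eta^{N+1}.$$
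By (\ref{eq-beta}), the third term is a multiple of $\sigma^{N-1}\eta^2$. We let $Y$ be $Y_0+Y_1$ plus a root of $\wp=(\beta\varphi_0)^N$.

In both cases (\ref{eq-AS}) takes the stated form for some $h\in C'$. The coordinate $Y$ vanishes at the point, because $f/u_0$ does. Finally, translating $Y$ by $c'r$ with $c'\in O'$ changes the residue of $h$ by $\pm(\bar c'^q-\bar c')$. So we can make $h$ a unit.
\end{proof}

\subsection{}\label{final} At each point of $\Sigma$, take coordinates as in Lemma \ref{normalform}, and consider the open ideal
$$\fa'=(Y^q,\ r^q,\ \xi_1^2,\ \xi_2^2,\ \dots,\ \eta^{N+1}).$$
Here and below, all terms containing $\eta$ are to be omitted if $p\nmid n$. These ideals define an ideal sheaf on $\ES_3$ with zero locus $\Sigma$. We define $\ES_K$ to be its normalized blow-up.

\begin{theorem}\label{thm-logsm}
The scheme $\ES_K$ is a projective model of $\Sh_K$ over $O'$, and it has properties (1) and (2) of Theorem A.
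\end{theorem}
\begin{proof}
All our centers lie in the special fiber, so $\ES_K$ is a projective model. By Proposition \ref{second} and (\ref{L3}), we may assume that $\ES_3$ has reduced special fiber. Apply Lemma \ref{bertini} $n$ times, starting from the boundary in Proposition \ref{second}. We get divisors $H_1,\dots,H_n$ whose equations at each point of $\Sigma$ are congruent to the $n$ coordinates $Y,\xi_j,\eta$ modulo $\m\fa'$. The enlarged pair is log smooth at all closed points outside $\Sigma$. We give $\ES_K$ the preimage of this boundary. It remains to examine the points above $\Sigma$.

Take lifts of the equations of the $H_j$ as new coordinates on $C'$, keeping the names $Y,\xi_j,\eta$. The ideal $\fa'$ does not change, and the equation of Lemma \ref{normalform} remains valid modulo $\m\fa'$. Give $\Spec C'$ the boundary $\{\varpi Y\eta\prod_j\xi_j=0\}$. Then $\n=\m$, and $\dlog Y$, $\dlog\xi_j$, $\dlog\eta$ form a basis of $\Omega$.

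The monomial $r^{q-1}Y$ is integral over $\fa'$, and
\begin{equation}\label{eq-lambda}
\lambda(r^{q-1}Y)^q=\lambda(r^q)^{q-1}\lambda(Y^q).
\end{equation}
If $p\mid n$, then
$$(\sigma^{N-1}\eta^2)^{N(N+1)}=(r^q)^{N^2-1}(\eta^{N+1})^{2N}\in\fa'^{\,N^2+2N-1},$$
and $N^2+2N-1>N(N+1)$. So $\sigma^{N-1}\eta^2$ is integral over $\fa'$, and $\lambda(\sigma^{N-1}\eta^2)=0$ at every closed point. Thus \S\ref{setup-key} applies, and at a degenerate point we have
$$-\lambda(r^{q-1}Y)\dlog Y+2\sum_j\lambda(\xi_j^2)\dlog\xi_j+\bar h_1\lambda(\eta^{N+1})\dlog\eta=0.$$
So $\lambda(r^{q-1}Y)$, $\lambda(\xi_j^2)$ and $\lambda(\eta^{N+1})$ all vanish. By (\ref{eq-lambda}), one of $\lambda(Y^q)$ and $\lambda(r^q)$ vanishes. The equation of the hypersurface gives $\lambda(Y^q)+\bar h\lambda(r^q)=0$ with $\bar h\neq0$, so both vanish. This is impossible, since one of the generators of $\fa'$ generates it at the point. Hence there are no degenerate points, and Lemma \ref{key} proves (1).

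The chart of the normalized blow-up of $\Spec C'$ on which $r^q$ generates $\fa'$ is obtained by adjoining $Y/r$, $\xi_j/r^{q/2}$ and $\eta/r^{q/(N+1)}$. Its special fiber is an affine $n$-space, with coordinates $y,\bar\xi_j,\bar\eta$, say. In it, the special fiber of $\ES_K$ is given by
$$y^q-y+\bar h+\sum_j\bar\xi_j^{\,2}+\bar h_1\bar\eta^{\,N+1}=0.$$
Translating $y$ and scaling the other variables, we get (2).
\end{proof}

\section{Semistable reduction and compatibility}

A model over a discrete valuation ring is called \emph{semistable} if it is regular and its special fiber is a reduced divisor with normal crossings.

\begin{theorem}\label{thm-ss}
There is a finite extension $L/F$ such that $\Sh_K\otimes_FL$ has a projective semistable model over $O_L$.
\end{theorem}
\begin{proof}
A log regular scheme can be made regular by a log blow-up which is an isomorphism over its regular locus, see \cite[\S5]{Ni} and \cite[\S3]{IlT}. Apply this to the log smooth pair of Theorem \ref{thm-logsm}. We get a regular projective log smooth pair $(\ES',D')$ with the same generic fiber, and $D'$ has normal crossings.

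Remove the horizontal components from $D'$. The pair is still log regular. It is also still log smooth. Indeed, $\dlog\varpi$ is nonzero in the new space $\widetilde\Omega$, because its image in the old one is nonzero.

So $\ES'$ is log smooth over $O'$, with trivial log structure on the generic fiber. Such a scheme becomes semistable after a finite base change followed by a log blow-up. This is a consequence of the subdivision theorem in \cite[Chapter III]{KKMS}, see \cite[Theorem 1.8]{Sa}. The log blow-up is projective and does not change the generic fiber. The resulting model is of finite presentation over the integers of a finite extension of $F^{\mathrm{nr}}$, so it descends to the integers of a finite extension of $F$.
\end{proof}

\begin{proposition}\label{prop-indep}
Assume that $p\nmid n$. For a given $O'$, the model $\ES_K$ is independent of all choices made in its construction. As the level away from $p$ varies, the $\ES_K$ form a tower with finite \'etale transition morphisms, and the action of $I\times G(\mathbb{A}_f^p)$ on the generic fibers extends to it.
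\end{proposition}
\begin{proof}
The ideals $J_i$ and $\mathfrak{t}_i$ are defined in terms of the points $W_i$ and $Z_i$. So $\ES_2$ and $\ES_3$ involve no choices. The points $W_i$ and $Z_{i-1}$ lie on the same group $\G_{i-1}$. Hence a change of coordinate on that group multiplies $t_i=z_{i-1}/w_i$ by a unit with residue $1$ at $b_x$, and $\Sigma$ involves no choices either.

At a point of $\Sigma$, let $\mathfrak{j}$ be the $(n-1)$-th Fitting ideal of $\Omega^1_{\ES_3/O'}$. It is generated by the partial derivatives of the equation in Lemma \ref{normalform} (1). Since $r^q$ divides $p$, we find $\mathfrak{j}=(r^{q-1},\xi_1,\dots,\xi_{n-1})$. Therefore $\mathfrak{j}^2+(r^q)$ has the same integral closure as $(r^q,\xi_1^2,\dots,\xi_{n-1}^2)$. The equation shows, by the valuative criterion, that $Y^q$ lies in this integral closure. So $\ES_K$ is the normalized blow-up of the ideal which equals $\mathfrak{j}^2+(r^q)$ at the points of $\Sigma$ and is trivial elsewhere. The ideal $(r^q)$ is determined by $(r^q)^{nq}=(\pi)$. This proves independence.

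An element of $I$ replaces $Z_i$ by $c_iZ_i$ and $W_i$ by $c_iW_i+c_i'Z_{i-1}$, with $c_i\in\mathbb{F}_q^\times$ and $c_i'\in\mathbb{F}_q$. This preserves $J_i$ and $\mathfrak{t}_i$. It multiplies $u_i$ by a unit with residue $1$ at $b_x$, so it preserves $\Sigma$. Hence $I$ acts on $\ES_K$.

Finally, the transition morphisms and the elements of $G(\mathbb{A}_f^p)$ give finite \'etale morphisms between the models $\ES_0$, and these respect the chain $(\G_i,\alpha_i)$. Each step of the construction commutes with such morphisms, and one ring $O'$ serves for all levels, since the conditions imposed on it are local. This gives the remaining assertions.
\end{proof}

\end{document}
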